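\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ct}{ct}

\begin{document}
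\title{Counting Quartic Polynomials with Galois Group $A_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be large. We prove that there are $H^{2+o(1)}$ integer quartic polynomials of height at most $H$ with Galois group $A_4$, and that $O(H^2(\log H)^{1.81})$ of them are monic. The second bound improves on the bound $O(H^{2.91})$ of Chow and Dietmann. It implies that almost all irreducible monic quartics whose Galois group is not $S_4$ are dihedral.
\end{abstract}

\maketitle

\section{Introduction}

The problem of counting integer polynomials with a given Galois group goes back to van der Waerden \cite{vdW}. Polynomials are ordered by their \emph{height}, the largest absolute value of a coefficient. A theorem of Bhargava \cite{Bh} states that only $O(H^{n-1})$ monic polynomials of degree $n\ge 3$ and height at most $H$ have Galois group other than $S_n$. The reducible polynomials already attain this bound, and much less is known about the individual transitive groups.

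\begin{definition}
For a transitive group $G\subset S_4$, let $N_G(H)$ be the number of quartic polynomials in $\Z[x]$ of height at most $H$ which are irreducible over $\Q$ and have Galois group $G$. Let $M_G(H)$ be the number of these which are monic.
\end{definition}

For the three imprimitive groups, Chow and Dietmann \cite{CD} proved that
\begin{equation}\label{eqn_cd}
M_{D_4}(H)\asymp H^2(\log H)^2,\qquad M_{V_4}(H)+M_{C_4}(H)\ll H^2\log H.
\end{equation}
Anderson, Chow, Dietmann, Hokken, and Koymans \cite{ACDHK} have recently found an asymptotic formula for $N_{D_4}(H)$. In these cases the cubic resolvent has a rational root.

For $A_4$ the resolvent is irreducible, and the known estimates are much weaker. Dietmann's bound \cite{Di} of $O(H^{2+\sqrt2+\eps})$ was improved in \cite{CD}, where it is shown that
\begin{equation}\label{eqn_cd_a4}
H\ll M_{A_4}(H)\ll H^{5/2+1/\sqrt6+\eps},\qquad \tfrac52+\tfrac1{\sqrt6}=2.908\ldots
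\end{equation}
We refer to \cite{BBM} for lower bounds in higher degree. These results leave open how many irreducible monic quartics have a group other than $S_4$, and which group is the most common among them. In the non-monic case Bhargava's method gives $N_{A_4}(H)\ll H^4$. One expects the exponent $2$, since there are about $H^5$ polynomials, and a discriminant of size $H^6$ should be a square with probability about $H^{-3}$.

We confirm this exponent, and we answer both questions about monic quartics.

\begin{theorem}\label{thm_main}
For every $\eps>0$ and all large $H$ we have
$$H^2\ll N_{A_4}(H)\ll_\eps H^{2+\eps}.$$
\end{theorem}

\begin{theorem}\label{thm_monic}
We have $M_{A_4}(H)\ll H^2(\log H)^{1.81}$.
\end{theorem}

Since $1.81<2$, comparison with \eqref{eqn_cd} gives the following.

\begin{corollary}
The number of irreducible monic integer quartics of height at most $H$ whose Galois group is not $S_4$ has order of magnitude $H^2(\log H)^2$. All but a proportion $O((\log H)^{-0.19})$ of them have Galois group $D_4$.
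\end{corollary}

\begin{remarks}\hfill
\begin{itemize}
\item We do not obtain an asymptotic formula for $N_{A_4}(H)$. We also do not expect Theorem \ref{thm_monic} to be sharp: the lower bound in \eqref{eqn_cd_a4} is probably closer to the truth.
\item As in \cite{CD}, we first fix the invariants $I$ and $J$ of the quartic. We then bound the number of polynomials in terms of $h_2(k)=|\Cl(k)[2]|$, where $k$ is the cyclic cubic resolvent field. The estimate $h_2(k)\ll\Disc(k)^{0.2785}$ of Bhargava, Shankar, Taniguchi, Thorne, Tsimerman, and Zhao \cite{BSTTTZ} would give only the exponent $3.12$ in Theorem \ref{thm_main}, so we must average over $k$.
\item In \cite{BSTTTZ}, each $2$-torsion class is represented by a small element of square norm, and these elements are counted in a fixed field. We count in the opposite order, fixing the coordinates of the element and letting the field vary. The square norm condition then becomes the equation of a conic.
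\end{itemize}
\end{remarks}

\noindent{\bf Outline of the paper.}
Section \ref{sec_param} parametrizes the possible invariants by pairs of Eisenstein integers, and Section \ref{sec_div} contains a lemma on divisor sums. In Section \ref{sec_conics} we use conics to bound $h_2(k)$ on average, and in Section \ref{sec_main} we prove Theorem \ref{thm_main}.

For Theorem \ref{thm_monic} we cannot afford to lose even one logarithm. In Section \ref{sec_points} we therefore estimate the average number of integral points on elliptic curves with square discriminant, and we deduce the theorem in Section \ref{sec_monic}. We end with two examples in Section \ref{sec_examples}.

Throughout, $\tau$ is the divisor function, $\omega$ counts distinct prime factors, and implied constants may depend on $\eps$.

\section{The Parametrization of Cyclic Resolvents}\label{sec_param}

We identify a quartic polynomial with the binary form $F=\sum_{i=0}^4a_ix^{4-i}y^i$. Its invariants
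\begin{align*}
I&=12a_0a_4-3a_1a_3+a_2^2,\\
J&=72a_0a_2a_4+9a_1a_2a_3-27a_0a_3^2-27a_1^2a_4-2a_2^3
\end{align*}
satisfy $27\Disc(F)=4I^3-J^2$. Let $\calC$ be the set of $(I,J)\in\Z^2$ for which $T^3-3IT-J$ defines a cyclic cubic field. This polynomial is a cubic resolvent of $F$, so $(I,J)\in\calC$ whenever $F$ has Galois group $A_4$.

Write $\rho=(-1+\sqrt{-3})/2$ and $\OO=\Z[\rho]$.

\begin{definition}
An element $\pi\in\OO$ is \emph{admissible} if $\pi\ne\pm1$ and $m=|\pi|^2$ is squarefree and prime to $3$. For such $\pi$ we fix a complex cube root $\zeta$ of $\pi/\ov\pi$, and we let $k_\pi$ be the real subfield of $\Q(\rho,\zeta)$.
\end{definition}

The element $\pi/\ov\pi$ is not a cube in $\Q(\rho)$, and $\ov\zeta=\zeta^{-1}$. Complex conjugation commutes with $\zeta\mapsto\rho\zeta$, so $k_\pi$ is a cyclic cubic field. By Kummer theory its conductor is $m$ or $9m$, and it determines $\pi$ up to sign and conjugation.

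The following parametrization is classical; a version of it is used in \cite{CD}.

\begin{proposition}\label{prop_param}
For each $(I,J)\in\calC$ there are an admissible $\pi$ and a nonzero $c\in\OO$ such that
\begin{equation}\label{eqn_param}
I=m|c|^2,\qquad J=m\bigl(\pi c^3+\ov{\pi c^3}\bigr).
\end{equation}
Conversely, every such $(\pi,c)$ gives an element of $\calC$, whose cubic field is $k_\pi$. We have $4I^3-J^2=3(mn)^2$, where $n$ is the positive integer
$$n=\bigl|\pi c^3-\ov{\pi c^3}\bigr|/\sqrt3.$$
\end{proposition}

\begin{proof}
The discriminant $27(4I^3-J^2)$ of the cubic is a nonzero square, so $4I^3-J^2=3y^2$ with $y\in\Z$. Then $\alpha=(J+y\sqrt{-3})/2$ has trace $J$ and norm $I^3$, and lies in $\OO$. Unique factorization gives $\alpha=\pi^2\ov\pi c^3$ up to a unit, with $|\pi|^2$ squarefree and prime to $3$. The unit can be absorbed into $\pi$. This proves \eqref{eqn_param} and $|y|=mn$.

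The roots of $T^3-3IT-J$ are $\gamma+\ov\gamma$ with $\gamma^3=\alpha$. If $\pi=\pm1$ one of them is rational, so $\pi$ is admissible. For any admissible $\pi$ we may take $\gamma=\pi c/\zeta$, and then $\gamma+\ov\gamma$ generates $k_\pi$.
\end{proof}

\begin{definition}
We let $\calS(X)$ be the set of pairs $(\pi,c)$ as above with $m|c|^2\le X$. We regard $I,J,m,n$ as functions on this set.
\end{definition}

\section{A Lemma on Divisor Sums}\label{sec_div}

Let $X$ be large, and set $X_0=X^{1/(\log\log X)^2}$. We factor each positive integer as $d=d^\flat d^\sharp$, where $d^\flat$ is composed of the primes $p\le X_0$ and $d^\sharp$ of the others.

\begin{definition}\label{def_density}
Fix $C\ge1$. Let $\delta\ge0$ be a multiplicative function with
$$\delta(p)\le C/p,\qquad \delta(p^j)\le Cp^{-\max(2,\,j/C)}\quad(j\ge2).$$
A finite family $(d_a)$ of positive integers $\le X^C$ has \emph{size $K$ and density $\delta$} if
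$$|\{a: q\mid d_a\}|\le K\delta(q)\qquad\text{for all }q\le X^{1/C}.$$
\end{definition}

Our families will come from polynomials of degree at most $4$, in at most three variables, with bounded content. It is standard that such a polynomial vanishes on a proportion $O(j^2p^{-j/4})$ of the residue classes modulo $p^j$. Thus we will only have to check the conditions on $\delta(p)$ and $\delta(p^2)$.

The method of the next lemma is due to Erd\H os \cite{Er}.

\begin{lemma}\label{lem_div}
Let $(d_a)$ have size $K$ and density $\delta$, and fix $B\ge1$ and $\eta>0$. The following hold, with constants depending only on $B,C,\eta,\eps$.
\begin{enumerate}
\item $\sum_a\tau(d_a)^B\ll K(\log X)^{O(1)}$ and $\sum_a\tau(d_a^\sharp)^B\ll K(\log X)^\eps$.
\item $|\{a: d_a^\flat>X^\eta\}|\ll K(\log X)^{-B}$.
\item If $w\le\tau^2$ is multiplicative, $w(p)=2$, and $w(p^j)$ is nondecreasing in $j$, then
$$\sum_aw(d_a)\ll K(\log X)^\eps\exp\Bigl(\sum_{p\le X}\delta(p)\Bigr).$$
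\end{enumerate}
\end{lemma}

\begin{proof}
(1). By Landreau's inequality \cite{La}, there is $B'=B'(B,C)$ such that
\begin{equation}\label{eqn_landreau}
\tau(d)^B\ll\sum_{q\mid d,\ q\le X^{1/(2C)}}\tau(q)^{B'}\qquad(d\le X^C).
\end{equation}
The first sum is therefore $\ll K\prod_{p\le X}(1+O(1/p))$. For the second sum only the primes $X_0<p\le X$ occur, and the product is $(\log\log X)^{O(1)}$.

(2). We may assume $\eta\le1/C$. If $d_a^\flat>X^\eta$, then $d_a^\flat$ has a divisor $q$ with $X^{\eta/2}<q\le X^\eta$. With $\sigma=1/\log X_0$, the number of such $a$ is at most
$$KX^{-\sigma\eta/2}\prod_{p\le X_0}\sum_{j\ge0}\delta(p^j)p^{j\sigma}\ll Ke^{-\eta(\log\log X)^2/2}(\log X)^{O(1)}.$$

(3). By (1), (2), and Cauchy's inequality, we may discard the terms with $d_a^\flat>X^{1/(2C)}$. Write $w=1*h$, so that $0\le h\le\tau^2$ and $h(p)=1$. For the remaining terms, \eqref{eqn_landreau} gives
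$$w(d_a)\ll\sum_{q\mid d_a^\flat}h(q)\sum_{q'\mid d_a^\sharp,\ q'\le X^{1/(2C)}}\tau(q')^{B'}.$$
Here $qq'\le X^{1/C}$, so the sum over $a$ is
$$\ll K(\log\log X)^{O(1)}\prod_{p\le X_0}\bigl(1+\delta(p)+O(p^{-2})\bigr),$$
as required.
\end{proof}

\section{Elements of Square Norm and Conics}\label{sec_conics}

The goal of this section is the following estimate.

\begin{proposition}\label{prop_h2}
Summing over admissible $\pi$, we have
$$\sum_{|\pi|^2\le X}h_2(k_\pi)\ll X(\log X)^{1+\eps}.$$
Consequently
\begin{equation}\label{eqn_h2_S}
\sum_{(\pi,c)\in\calS(X)}h_2(k_\pi)\ll X(\log X)^{2+\eps}.
\end{equation}
\end{proposition}

\subsection{Small representatives}

Let $k=k_\pi$, with norm $\N$. The $2$-Selmer group $S(k)$ consists of the elements of $k^*$ which generate the square of an ideal, modulo ${k^*}^2$. It is an extension of $\Cl(k)[2]$ by the units modulo squares (see \cite[Section 3]{CT}), so it has order $8h_2(k)$. Its totally positive subgroup $S^+(k)$ therefore has order at least $h_2(k)$.

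Each element of $k$ is uniquely of the form $\beta(v)=s+g\zeta+\ov g\zeta^{-1}$ with $v=(s,g)\in\Q\times\Q(\rho)$. We set
\begin{gather*}
R(v)=s^2-|g|^2,\qquad D(v)=s^2-4|g|^2,\\
Q_v(\pi)=(s^3-3s|g|^2)\pi\ov\pi+g^3\pi^2+\ov g^3\ov\pi^2.
\end{gather*}
The characteristic polynomial of $\beta(v)$ is then
\begin{equation}\label{eqn_charpoly}
T^3-3sT^2+3R(v)T-Q_v(\pi)/m.
\end{equation}
For $v\in\Z\times\OO$, the function $Q_v$ is an integral \emph{quadratic} form on $\OO\simeq\Z^2$. Its discriminant is
\begin{equation}\label{eqn_discQ}
-3\bigl((s^3-3s|g|^2)^2-4|g|^6\bigr)=-3D(v)R(v)^2.
\end{equation}
If $v$ is primitive in $\Z\times\OO\simeq\Z^3$, the content of $Q_v$ is divisible by no prime $p\ge5$. Its valuations at $2$ and $3$ are bounded by compactness, because $Q_v\ne0$ for every nonzero $p$-adic $v$.

\begin{lemma}\label{lem_rep}
Every nontrivial class in $S^+(k_\pi)$ contains an element $m\beta(tv)$, where $t\ge1$ is an integer and $v\in\Z\times\OO$ is primitive, such that:
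\begin{enumerate}
\item $|tv|\ll m^{1/3}$, $R(v)>0$, and $D(v)\ne0$;
\item $t^3Q_v(\pi)=y^2$ for an integer $0<y\ll m$;
\item if $p\nmid6tD(v)$ and $p\,\|\,R(v)$, then $p\nmid y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta_0$ represent the class, with $(\beta_0)=\mfb^2$, and let $\mfm$ be the ideal with $\mfm^3=(m)$. The lattice $\sqrt{\beta_0}\cdot3\mfm\mfb^{-1}\subset\R^3$ has covolume $O(m^2)$. By Minkowski's theorem there is a nonzero $x\in3\mfm\mfb^{-1}$ such that all conjugates of $\beta=\beta_0x^2/m$ are $O(m^{1/3})$. We have $\beta\mfm=\mfa^2$, where $\mfa=x\mfb\mfm^{-1}$ is an integral ideal divisible by $3$.

The coordinates of $\beta$ are the traces of $\beta/3$ and $\beta/(3\zeta)$ from $k(\rho)$ to $\Q(\rho)$. These two elements are integral away from $m$. Above a prime $p\mid m$ they have valuation at least $-2/3$, where $p$ has valuation $1$. Their traces are therefore integral, so $\beta=\beta(tv)$ with $t,v$ as stated and $|tv|\ll m^{1/3}$. By \eqref{eqn_charpoly} we obtain (2) with $y=\N\mfa$, and total positivity gives $R(v)>0$.

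Suppose that $D(v)=0$. Then $\beta(v)=(g\zeta+s/2)^2\zeta^2/(g\zeta^3)$, so $m\beta=r\xi^2$ with $r\in\Q(\rho)$ and $\xi\in k(\rho)$. Since $\N(m\beta)=(my)^2$, taking norms shows that $r$ is a square in $\Q(\rho)$. Thus the positive number $m\beta$ is a square in $k(\rho)$, hence in $k$, and the class is trivial. This proves (1).

For (3), suppose that $p\mid y$. If $p\mid m$, the unique prime of $k$ above $p$ divides $\beta$. Then $p$ divides the trace $3ts$, hence also $D(v)=4R(v)-3s^2$, a contradiction. If $p\nmid m$, the conjugates of $\beta$ in $\ov\Q_p$ have nonnegative even valuations. By \eqref{eqn_charpoly} at least two of these valuations are positive. Hence $p^2\mid3t^2R(v)$, again a contradiction.
\end{proof}

\subsection{Counting points on one conic}

We now fix $t$ and $v$, and let $\pi$ vary. Write $D=D(v)$ and $R=R(v)$.

\begin{definition}
A prime $p$ is \emph{nonsplit} for $(t,v)$ if $p\nmid6t$, $p\,\|\,DR$, and $tQ_v$ is not the square of a linear form modulo $p$. We let $d_t(v)$ be $|DR|$ divided by the product of the nonsplit primes. We let $w$ be the multiplicative function with $w(p)=2$ and $w(p^j)=2j+1$ for $j\ge2$.
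\end{definition}

The covering of a conic by lattices in the next proof follows Heath-Brown \cite{HB} and Browning and Heath-Brown \cite{BHB}. We need a more careful count of the lattices.

\begin{lemma}\label{lem_conic}
Let $v$ be primitive with $DR\neq0$. The number of admissible $\pi$ with $m\le X$ which satisfy (2) and (3) of Lemma \ref{lem_rep} is
$$\ll2^{\omega(t)}w(d_t(v))\biggl(1+\Bigl(\frac{X^2}{t^{3/2}|D|R^2}\Bigr)^{1/3}\biggr).$$
\end{lemma}

\begin{proof}
Write $t=t_0t_1^2$ with $t_0$ squarefree, and $z=y/(t_0^2t_1^3)$. Then $t_0z^2=Q_v(\pi)$, so $z$ is an integer. The vectors $(\pi,z)\in\Z^3$ are pairwise nonproportional, because $\pi$ is primitive and $z>0$. They lie in a box centered at the origin, of volume $O(X^2/t^{3/2})$.

Let $p\mid DR$, and let $b$ be the valuation at $p$ of \eqref{eqn_discQ}. Choose coordinates over $\Z_p$ in which $Q_v=ux_1^2+u'x_1x_2+u''x_2^2$, with $u$ having the valuation of the content. Completing the square gives
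$$(2ux_1+u'x_2)^2-4ut_0z^2=-3DR^2x_2^2.$$
Let $A$ be the maximal order of $\Q_p[T]/(T^2-4ut_0)$. The linear map
$$\Z_p^3\to A,\qquad(x_1,x_2,z)\mapsto2ux_1+u'x_2+zT$$
is surjective for $p\ge5$, and has bounded cokernel for $p=2,3$. It sends our vectors to elements whose norm is divisible by $p^b$. If $A$ is a domain, these elements form one ideal of index at least $p^b$. If $A\simeq\Z_p^2$, they form the union of the $b+1$ ideals $p^i\Z_p\times p^{b-i}\Z_p$.

Suppose that $p\nmid6t$ and $p\,\|\,DR$. Then $A$ is a domain exactly when $p$ is nonsplit. Otherwise two ideals suffice: either $b=1$, or $b=2$ and condition (3) excludes $pA$. In general $b\le2j$ if $p\ge5$ and $p^j\,\|\,DR$. Our vectors therefore lie in $O(2^{\omega(t)}w(d_t(v)))$ sublattices of $\Z^3$, each of index $\gg|D|R^2$.

We count in one sublattice by Jarn\'ik's convexity argument. Rescale the box to $[-1,1]^3$, so that the lattice has covolume $\gg\kappa=t^{3/2}|D|R^2/X^2$. Dividing each vector by its coordinate of largest absolute value, we obtain points of a nonsingular conic in one of three squares $[-1,1]^2$. For $K\ge1$, the part of a conic in such a square can be cut into $O(K)$ arcs, each of length and total curvature at most $1/K$. Three vectors on one arc have a nonzero determinant of size $O(K^{-3})$. This is impossible when $K$ is a large multiple of $1+\kappa^{-1/3}$, and the lemma follows.
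\end{proof}

\subsection{Proof of Proposition \ref{prop_h2}}

The trivial classes contribute $O(X)$. For the others, fix $t$, so that $|v|\le V$ with $V\asymp X^{1/3}/t$. Set
$$Y(v)=\bigl(V^6/(|D|R^2)\bigr)^{1/3}\gg1.$$
By Lemmas \ref{lem_rep} and \ref{lem_conic}, the nontrivial classes contribute
\begin{equation}\label{eqn_sum_t}
\ll\sum_tt^{3/2+\eps}\,\Sigma_t,\qquad\Sigma_t=\sum_vw(d_t(v))Y(v),
\end{equation}
where $v$ runs over the primitive vectors with $|v|\le V$, $R>0$, and $D\ne0$.

Each value $N=|g|^2$ arises from $O(X^\eps)$ elements $g$. Hence
\begin{equation}\label{eqn_Y}
\sum_vY(v)^{5/4}\ll X^\eps V^{5/2}\sum_{1\le s\le V}\ \sum_{\substack{0\le N<s^2\\4N\ne s^2}}|s^2-4N|^{-5/12}(s^2-N)^{-5/6}\ll X^\eps V^3,
\end{equation}
the inner sum being $O(s^{-1/2})$. The same computation with integrals gives $\int_{|v|\le V}Y(v)^{5/4}\,dv\ll V^3$. As $w(d_t(v))\ll X^\eps$, it follows from \eqref{eqn_Y} that the terms $t>X^{1/6}$ contribute $O(X)$ to \eqref{eqn_sum_t}.

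Let $t\le X^{1/6}$, so that $V\gg X^{1/6}$. By \eqref{eqn_Y} again, the $v$ with $Y(v)>V^{1/4}$ contribute $O(V^3)$ to $\Sigma_t$. Consider those with $Z\le Y(v)<2Z$, where $1\ll Z\le V^{1/4}$. They lie in a semialgebraic region of bounded complexity and of volume $O(V^3Z^{-5/4})$. By Davenport's lemma \cite{Da}, for $q\le V^{1/10}$ each residue class modulo $q^2$ contains
$$\ll V^3Z^{-5/4}q^{-6}+V^2\ll V^3Z^{-5/4}q^{-6}$$
of them.

The condition $q\mid d_t(v)$ depends only on $v$ modulo $q^2$. Let $\delta(q)$ be the proportion of classes satisfying it. For $p\ge5$ the conics $D=0$ and $R=0$ are smooth and distinct modulo $p$. Thus $p^2\mid DR$ has density $O(p^{-2})$, and $p\,\|\,DR$ has density $2/p+O(p^{-2})$. In the latter case $Q_v$ has rank one modulo $p$. Since $Q_{\lambda v}=\lambda^3Q_v$, scaling by a nonresidue $\lambda$ shows that a prime $p\nmid6t$ is nonsplit for exactly half of these classes. Therefore
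$$\delta(p)=1/p+O(p^{-2})\qquad(p\nmid6t),$$
while $\delta(p)\ll1/p$ for $p\mid6t$.

Lemma \ref{lem_div} (3) now bounds the contribution of this range to $\Sigma_t$ by $O(t^\eps V^3Z^{-1/4}(\log X)^{1+\eps})$. Summing over dyadic $Z$ gives $\Sigma_t\ll t^{-3+\eps}X(\log X)^{1+\eps}$, and the first assertion follows from \eqref{eqn_sum_t}. For each $\pi$ there are $O(X/m)$ choices of $c$, so partial summation gives \eqref{eqn_h2_S}. \qed

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

\subsection{Forms with given invariants}

We start with an elementary lemma, which we will use again in Section \ref{sec_monic}.

\begin{lemma}\label{lem_spacing}
Let $F$ be a real binary quartic form with $I>0$. If $|F(x,1)|\le B$ at $N$ real points which are at least $\xi$ apart, then $N\ll1+B^{1/2}I^{-1/4}\xi^{-1}$.
\end{lemma}

\begin{proof}
The inequality defines a union of at most four intervals. If $N\ge8$, one of them has length $\ell\gg N\xi$. After translating it to $[0,\ell]$, which does not change $I$, the coefficient of $x^j$ is $O(B\ell^{-j})$. Hence $I\ll B^2\ell^{-4}$.
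\end{proof}

\begin{proposition}\label{prop_fiber}
Let $(I,J)\in\calC$ have cubic field $k$, and let $u$ be the largest integer with $u^4\mid I$ and $u^6\mid J$. The number of $A_4$-quartics of height at most $H$ with these invariants is
$$\ll H^{1/2+\eps}I^{-1/4}\,u\,h_2(k).$$
\end{proposition}

\begin{proof}
We may assume $I\le16H^2$, since otherwise there are none. The group $\PGL_2$ acts by $F\cdot\gamma=(\det\gamma)^{-2}F\circ\gamma$, preserving $I$ and $J$. We count in three steps.

\smallskip
\emph{Rational orbits.} Let $\phi\in k$ be a root of $T^3-3IT+J$, and set $z(F)=(4a_0\phi+3a_1^2-8a_0a_2)/3$. By a theorem of Cremona and Fisher \cite{CF}, two of our forms are $\PGL_2(\Q)$-equivalent if their elements $z(F)$ agree in $k^*/{k^*}^2$. With the roots $\theta_i$ of $F$ suitably ordered, we have
$$z(F)=a_0^2(\theta_1+\theta_2-\theta_3-\theta_4)^2.$$
The splitting field of $F$ is unramified outside $\Disc(F)$, so $z(F)$ has even valuation at all other primes. There are at most $8^{1+\omega(\Disc(F))}h_2(k)\ll H^\eps h_2(k)$ such square classes.

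\smallskip
\emph{Integral orbits in a rational orbit.} Fix an integral $F$. A coset $\gamma\PGL_2(\Z)$ is determined by its images in the Bruhat--Tits trees $\PGL_2(\Q_p)/\PGL_2(\Z_p)$. For a vertex $\gamma$, let $\nu(\gamma)$ be the least valuation of a coefficient of $F\cdot\gamma$. We must count the vertices with $\nu\ge0$. Always $\nu\le2v_p(u)+1$, because $I$ and $J$ have degrees $2$ and $3$.

If $p^{-2d}F(p^dx,y)$ is integral, then $p^d\mid a_3$ and $p^{2d}\mid a_4$. The discriminant lies in the ideal $(a_3^2,a_4)$, so $p^{2d}\mid\Disc(F)$. By the elementary divisor theorem, our vertices thus lie within distance $v_p(\Disc(F))/2$ of the identity.

The edges at a vertex correspond to the points of $\mathbb{P}^1(\mathbb{F}_p)$. Assign to each edge the multiplicity $\mu$ of its point as a root of $F_0=p^{-\nu}F\cdot\gamma$ modulo $p$. Crossing the edge $(0:1)$ replaces $F_0$ by the primitive part of $F_0(px,y)$, whose reduction has degree at most $\mu$ in $x$. So the multiplicities of the edges leading onward add up to at most $\mu$.

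It follows that at most four paths of any given length leave the identity, without backtracking, using only edges with $\mu>0$. Once a path crosses an edge with $\mu=0$, all later edges have $\mu=0$, and each such edge lowers $\nu$ by $2$. A path ending at a vertex with $\nu\geq 0$ contains at most $v_p(u)$ of them. The number of vertices is therefore at most $12(1+v_p(\Disc(F)))p^{v_p(u)}$, and it is $1$ if $p\nmid\Disc(F)$. The product over $p$ is $O(H^\eps u)$.

\smallskip
\emph{Forms in an integral orbit.} Suppose that $F$ and $F\cdot\gamma$ both have height at most $H$, where $\gamma\in\GL_2(\Z)$ has norm $\asymp T$. By the singular value decomposition, a rotation of $F$ has $a_3\ll HT^{-2}$ and $a_4\ll HT^{-4}$. Thus $1\le\Disc(F)\ll H^6T^{-4}$, and there are $O(\log H)$ dyadic ranges for $T$.

The longer column $(x,y)$ of $\gamma$ is primitive, satisfies $|F(x,y)|\le H$, and determines $\gamma$ up to $O(1)$ choices. By symmetry we may assume $|y|\asymp T$. The fractions $x/y$ are then $\gg T^{-2}$ apart, and $F(x/y,1)\ll HT^{-4}$. By Lemma \ref{lem_spacing} there are $O(H^{1/2}I^{-1/4})$ of them.

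\smallskip
Multiplying the three bounds proves the proposition.
\end{proof}

\subsection{Summing over the invariants}

The pair $(I/u^4,J/u^6)$ lies in $\calC$ and has the same cubic field as $(I,J)$. By Proposition \ref{prop_param} and \eqref{eqn_h2_S},
$$\sum_{(I,J)\in\calC,\ I\le X}u\,h_2(k)\ll\sum_{u\ge1}u\,(X/u^4)^{1+\eps}\ll X^{1+\eps}.$$
For $X\le16H^2$, Proposition \ref{prop_fiber} and partial summation now give
\begin{equation}\label{eqn_small_I}
|\{A_4\text{-quartics of height}\le H\text{ with }I\le X\}|\ll H^{1/2+\eps}X^{3/4}.
\end{equation}
Taking $X=16H^2$ proves the upper bound in Theorem \ref{thm_main}.

For the lower bound, fix one $A_4$-quartic field. By Schanuel's theorem \cite{Sc} it contains $\gg H^2$ elements of relative multiplicative height at most $H/6$. Only $O(H^{1/2})$ of them are rational, and all the others generate the field. The relative height of a generator is the Mahler measure of its primitive minimal polynomial, whose coefficients are therefore at most $H$ in absolute value. Each polynomial arises at most four times, so $N_{A_4}(H)\gg H^2$. \qed

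\section{Integral Points on Curves with Square Discriminant}\label{sec_points}

To each $(\pi,c)\in\calS(X)$ we attach the elliptic curve
\begin{equation}\label{eqn_curve}
E:\ y^2=x^3-432Ix-1728J,\qquad\Delta=2^{16}3^{10}(mn)^2.
\end{equation}
Let $r$ be its rank, and let $\mathcal{P}(\pi,c)$ be the set of its integral points with $|x|\le X^3$.

\begin{theorem}\label{thm_points}
We have
$$\sum_{(\pi,c)\in\calS(X)}|\mathcal{P}(\pi,c)|\ll X(\log X)^{1.81}.$$
\end{theorem}

Helfgott and Venkatesh \cite[Section 3]{HV} proved that an integral Weierstrass equation has
\begin{equation}\label{eqn_hv}
\ll C^{\omega(\Delta)}(\log|\Delta|)^2\,1.33^r
\end{equation}
integral points, with $C$ an absolute constant. The first two factors are too large for Theorem \ref{thm_points}. We will rework their sphere packing argument so as to remove most of these factors for nearly all curves in our family.

\subsection{Ranks and divisor sums}

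The following descent bound is in the manner of Brumer and Kramer \cite{BK}.

\begin{lemma}\label{lem_rank}
We have $2^r\ll h_2(k_\pi)\tau(n)$.
\end{lemma}

\begin{proof}
Let $e\in k=k_\pi$ be a root of the cubic in \eqref{eqn_curve}. The map $(x,y)\mapsto x-e$ embeds $E(\Q)/2E(\Q)$ in the classes of square norm in $k^*/{k^*}^2$. Since $|S(k)|=8h_2(k)$, it suffices to show that there are $O(\tau(n))$ possibilities for the valuations of $x-e$ modulo $2$.

If $p$ does not split in $k$, there is one prime above $p$. Its residue degree is odd, so the valuation there is even. If $p\ge5$ splits, then $p\nmid m$, the three roots $e_i$ lie in $\Z_p$, and $\prod_{i<j}(e_i-e_j)$ is $n$ times a unit. The valuations of the $x-e_i$ have even sum, and that of $x-e_i$ is even if $e_i$ is a simple root modulo $p$. This leaves one possibility if $p\nmid n$, and at most two if there is a simple root. Otherwise there are at most four, and $p^3\mid n$.
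\end{proof}

\begin{definition}
Fix a small $\eta>0$, and let $\ct(c)$ be the largest rational integer dividing $c$. A pair in $\calS(X)$ is \emph{regular} if
$$mn\ge X^{3/2-\eta},\qquad n^\flat\le X^\eta,\qquad\ct(c)\le X_0.$$
\end{definition}

\begin{lemma}\label{lem_averages}
For every fixed $B\ge1$ the following hold, the sums being over $\calS(X)$.
\begin{enumerate}
\item $\sum\tau(mn)^B\ll X(\log X)^{O(1)}$ and $\sum\tau(n^\sharp)^B\ll X(\log X)^{1+\eps}$.
\item $\sum\tau(n)\ll X(\log X)^{2+\eps}$.
\item The number of irregular pairs is $O(X(\log X)^{-B})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We fix whichever of $\pi$ and $c$ has smaller norm, and apply Lemma \ref{lem_div} in the other variable.

\smallskip
\emph{Fixed $c$ with $|c|^2\le X^{1/2}$.} Here $n=\ct(c^3)n'$, where $n'$ is the absolute value of a primitive linear form in $\pi$, and $\ct(c^3)$ divides $3\ct(c)^3$. The values $n'$ have size $O(X/|c|^2)$ and density $\delta(q)=1/q$. Moreover
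$$\sum_{0<|c|^2\le X}\tau(\ct(c^3))^B/|c|^2\ll\log X.$$

\smallskip
\emph{Fixed $\pi$ with $m\le X^{1/2}$.} Here $n$ is the absolute value of an integral binary cubic form in $c$, which has discriminant $81m^2$ and defines $k_\pi$. For $p\mid m$ it is $\Z_p$-equivalent to $u_1x_1^3+pu_2x_2^3$ with units $u_i$. Let $\chi$ be a primitive cubic character belonging to $k_\pi$. The values $n$ have size $O(X/m)$, and their density satisfies
$$\delta(p)=\frac{1+\chi(p)+\ov\chi(p)}p+O(p^{-2}),\qquad\delta(p^2)\ll p^{-2},$$
uniformly in $\pi$. Since $\chi$ is not real, $(L'/L)(\sigma,\chi)\ll\log(9m)$ for $\sigma\ge1$ by \cite[Theorem 11.4]{MV}. Hence
$$\exp\Bigl(\sum_{p\le X}\delta(p)\Bigr)\ll|L(1+1/\log X,\chi)|^2\log X\ll|L(1,\chi)|^2\log X.$$
By \cite[Proposition 2.2]{GS}, $L(1,\chi)\ll\log\log Q$ for all but $Q^{1/2}$ primitive characters of conductor at most $Q$. For the exceptions we use $L(1,\chi)\ll\log Q$. Summing dyadically, we obtain
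$$\sum_{|\pi|^2\le X}|L(1,\chi)|^2/|\pi|^2\ll(\log X)^{1+\eps}.$$

\smallskip
Lemma \ref{lem_div}, summed over the fixed variable, now gives (2) and the second part of (1). It also gives the first part of (1) with $n$ in place of $mn$. The same bound with $m$ in place of $mn$ is standard, and Cauchy's inequality combines the two.

For (3), the pairs with $\ct(c)>X_0$ number $O(X(\log X)/X_0)$. Among the others, those with $n^\flat>X^\eta$ are handled by Lemma \ref{lem_div} (2), applied with $\eta/2$. Finally, $mn\asymp I^{3/2}|\sin\arg(\pi c^3)|$. So if $mn<X^{3/2-\eta}$, then either $I\le X^{1-\eta/3}$, or the variable of larger norm lies in $O(1)$ sectors of angle $O(X^{-\eta/2})$ determined by the other. This accounts for $O(X^{1-\eta/4})$ pairs.
\end{proof}

\subsection{Repulsion of integral points}

We use the bound of Kabatiansky and Levenshtein \cite{KL}: a set of vectors in $\R^r$ with mutual angles at least $\vartheta$ has at most $2^{(\kappa(\vartheta)+o(1))r}$ elements. Here $\kappa$ is continuous near $60^\circ$, and $\kappa(60^\circ)=0.4014\ldots$. Set $\theta=0.402$.

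\begin{proposition}\label{prop_repulsion}
If $\eta$ is sufficiently small and $X$ is large, then every regular pair satisfies
$$|\mathcal{P}(\pi,c)|\ll\tau(n^\sharp)^2\,2^{\theta r}.$$
\end{proposition}

\begin{proof}
We first recall Tate's series for the canonical height. Duplication on $E$ acts on $x=(x_1:x_2)$ through a pair $G=(G_1,G_2)$ of integral quartic forms with resultant $\Delta^2$. Use the maximum norm $\|\cdot\|_p$ at finite places, and $\|(x_1,x_2)\|_\infty=\max(|x_1|,X^{1/2}|x_2|)$. For each place $v$, set
$$\Phi_v(P)=\frac{\|G(x_1,x_2)\|_v}{\|(x_1,x_2)\|_v^4},\qquad\psi_v(P)=\sum_{j\ge0}4^{-j-1}\log\Phi_v(2^jP).$$
With $x(P)=x_1/x_2$ in lowest terms, the product formula and telescoping give
\begin{equation}\label{eqn_height}
\hat h(P)=\log\max(|x_1|,X^{1/2}|x_2|)+\sum_v\psi_v(P).
\end{equation}
The resultant shows that $|\Delta|_p^2\le\Phi_p\le1$, so $\log|\Delta|_p\le\psi_p\le0$. For $p\ge5$, the only possible common zero of $G_1,G_2$ modulo $p$ is the singular point. Thus $\psi_p$ vanishes on the subgroup $E_0(\Q_p)$ of points with nonsingular reduction. There are four kinds of places left to consider.

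\begin{itemize}
\item At infinity, rescaling $x$ by $X^{1/2}$ makes the coefficients of $G$ bounded and its resultant equal to $(\Delta/X^3)^2\ge X^{-4\eta}$. Hence $\psi_\infty\ll\eta\log X$.
\item The primes $p\mid6n^\flat$ contribute $O(1+\log n^\flat)=O(\eta\log X)$ in total, because $m$ is squarefree.
\item If $p\mid m$ and $p\nmid6n$, then $p\mid I$, and $4I^3-J^2=3(mn)^2$ gives $p\,\|\,J$. The cubic in \eqref{eqn_curve} is Eisenstein, so $E(\Q_p)=E_0(\Q_p)$.
\item If $p\mid n^\sharp$, then \eqref{eqn_curve} is minimal at $p$. Otherwise $p^4\mid I$ and $p^6\mid J$, so $p^6$ would divide $\pi^2\ov\pi c^3$, and $p$ would divide $\ct(c)$. By the theorem of Kodaira and N\'eron \cite[Theorem VII.6.1]{Si},
$$[E(\Q_p):E_0(\Q_p)]\le\max(4,v_p(\Delta))\le(v_p(n)+1)^2.$$
\end{itemize}

Set $\lambda(P)=\log\max(|x(P)|,X^{1/2})$. For distinct nonzero real points we have
\begin{equation}\label{eqn_lambda}
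\lambda(P-P')\ge\min(\lambda(P),\lambda(P'))-O(1).
\end{equation}
Indeed, the roots of the cubic are $O(X^{1/2})$, so this is trivial unless $x(P)$ and $x(P')$ both exceed a large multiple of $X^{1/2}$. Such points lie on an arc around the origin, on which the elliptic logarithm has absolute value $\asymp x^{-1/2}$. The additivity of the logarithm then gives \eqref{eqn_lambda}.

Partition $\mathcal{P}(\pi,c)$ according to the classes modulo $E_0(\Q_p)$ for $p\mid n^\sharp$, and according to the position of $\lambda(P)$ in intervals $[T,T+\eta\log X)$. There are $O(\tau(n^\sharp)^2/\eta)$ parts, and we may take $T\ge\frac12\log X$. For $P\ne P'$ in one part, \eqref{eqn_height} and \eqref{eqn_lambda} give
$$\hat h(P)\le(1+O(\eta))T,\qquad\hat h(P-P')\ge(1-O(\eta))T,$$
with absolute implied constants.

After scaling, a part is therefore a set of vectors in the unit ball of $E(\Q)\otimes\R\simeq\R^r$ with mutual distances at least $1-O(\eta)$. At most one of them has length less than $1/3$. For two others, of lengths $a\le b$, the cosine of their angle is at most
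$$\frac{a^2+b^2-1+O(\eta)}{2ab}\le\frac12+O(\eta).$$
For small $\eta$, the Kabatiansky--Levenshtein bound shows that each part has $O(2^{\theta r})$ elements.
\end{proof}

\subsection{Proof of Theorem \ref{thm_points}}

Fix $\eta$ as in Proposition \ref{prop_repulsion}. For an irregular pair, \eqref{eqn_hv} and Lemma \ref{lem_rank} give
$$|\mathcal{P}(\pi,c)|\ll(\log X)^2\,\tau(mn)^{O(1)}h_2(k_\pi)^{1/2},$$
because $1.33<\sqrt2$. By H\"older's inequality, \eqref{eqn_h2_S}, and parts (1) and (3) of Lemma \ref{lem_averages}, these pairs contribute $O(X)$.

By Proposition \ref{prop_repulsion} and Lemma \ref{lem_rank}, the regular pairs contribute
\begin{align*}
&\ll\sum h_2(k_\pi)^\theta\,\tau(n)^\theta\,\tau(n^\sharp)^2\\
&\le\Bigl(\sum h_2(k_\pi)\Bigr)^\theta\Bigl(\sum\tau(n)\Bigr)^\theta\Bigl(\sum\tau(n^\sharp)^{2/(1-2\theta)}\Bigr)^{1-2\theta}.
\end{align*}
By \eqref{eqn_h2_S} and Lemma \ref{lem_averages}, this is $O(X(\log X)^{1+2\theta+\eps})$. Since $1+2\theta=1.804$, the theorem follows. \qed

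\section{Proof of Theorem \ref{thm_monic}}\label{sec_monic}

We use Mordell's correspondence between monic quartics and integral points (see also \cite{AH}). For $f=T^4+a_1T^3+a_2T^2+a_3T+a_4$, the classical syzygy of the quartic says that
\begin{equation}\label{eqn_point}
P_f=\bigl(9a_1^2-24a_2,\ 27(a_1^3-4a_1a_2+8a_3)\bigr)
\end{equation}
lies on the curve \eqref{eqn_curve}.

The coordinates of $P_f$ are constant multiples of the quadratic and linear coefficients of $f(T-a_1/4)$, and $I$ then determines the constant term. So the monic integer quartics with the same $I$, $J$, and $P_f$ have the form $f(T+\xi)$ with $\xi\in\frac14\Z$. Those of height at most $H$ satisfy $|f(\xi)|\le H$. By Lemma \ref{lem_spacing} there are $O(H^{1/2}I^{-1/4})$ of them, as $I\le16H^2$.

By \eqref{eqn_small_I}, only $O(H^{5/4+\eps})$ of the polynomials counted by $M_{A_4}(H)$ have $I\le H$. Each of the others has $X/2<I\le X$ for a power of two $X$ with $H\le X\le32H^2$. For large $H$ we then have $|x(P_f)|\le33H^2\le X^3$. Proposition \ref{prop_param} and Theorem \ref{thm_points} give
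$$M_{A_4}(H)\ll H^{5/4+\eps}+\sum_XH^{1/2}X^{3/4}(\log X)^{1.81}\ll H^2(\log H)^{1.81},$$
which completes the proof. \qed

\section{Numerical Examples}\label{sec_examples}

The following examples illustrate the constructions and can be checked by hand.

\begin{itemize}
\item {\bf $f=T^4+8T+12$, with resolvent field of conductor $9$.}

Here $(I,J)=(144,-1728)$, which corresponds to $\pi=\rho$ and $c=12$. We have $m=1$, $n=1728$, and $P_f=(0,1728)$.

\medskip
\item {\bf $f=T^4-T^3-7T^2+2T+9$, with resolvent field of conductor $163$.}

This polynomial is taken from \cite{CT}. Here $(I,J)=(163,-4075)$, which corresponds to $\pi=(-25+3\sqrt{-3})/2$ and $c=1$. We have $m=163$, $n=3$, and $P_f=(177,-351)$.

In Lemma \ref{lem_rep}, take $t=3$ and $v=(3,-\sqrt{-3})$. Then $R=6$, $D=-3$, and $Q_v(\pi)=675=3\cdot15^2$. The element $\beta=\beta(3v)$ has characteristic polynomial
$$T^3-27T^2+162T-135^2/163,$$
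and $163\beta$ defines a class in $S^+(k_\pi)$. Modulo $5$ this polynomial has the roots $0$, $3$, and $4$. Exactly one of the nonzero roots is a square, so the class is nontrivial.
\end{itemize}

\end{document}
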